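\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\sumequal}{\textsc{Sum-Equal}}

\title{Tight Space Bounds for Hamming Norm Estimation,\\
via $k$-Player Addition and Multilevel Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a turnstile stream, a vector $x\in\Z^N$ receives $m$ updates of magnitude at most $M$, and a basic task is to $(1\pm\eps)$-approximate its number $\|x\|_0$ of non-zero entries. The best known algorithm (Kane et al., PODS'10) uses $O(\eps^{-2}\log N\,(\log(1/\eps)+\log\log(mM)))$ bits. The lower bounds of Du et al.\ (2019) and Jiang et al.\ (2026) match it only when $\eps\ge 1/\mathrm{polylog}(mM)$.

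We close this gap. For $m\ge 2N^{1.01}$, $M\le 2^m$ and every sufficiently small $\eps$, the space complexity is $\Theta(\eps^{-2}\log(2\eps^2N)\log\log(mM))$ if $\eps\ge N^{-1/2}$, and $\Theta(N(\log\log(mM)+\log\min\{N,1/(\eps^2N)\}))$ otherwise. Failure probability $\delta$ multiplies the first bound by exactly $\Theta(\log(1/\delta))$ whenever $\log(1/\delta)\le(\eps^2N)^{0.99}$. The upper bounds come from a new algorithm. The lower bounds hold in strict turnstile streams and use no reduction to linear sketches. We also obtain tight bounds in the presence of a heavy hitters oracle, and a tight $\Omega(k\log k)$ communication bound for deciding whether $k$ integers sum to zero.
\end{abstract}

\section{Introduction}

Let $x\in\Z^N$ start at zero and undergo at most $m$ updates $x_i\gets x_i+v$ with $|v|\le M$. After one pass over the updates we wish to output a $(1\pm\eps)$-approximation to the \emph{Hamming norm} $\|x\|_0=|\{i: x_i\ne0\}|$, using as little memory as possible. This problem, also called $L_0$ estimation, was introduced in \cite{CDIM03} and is the version of counting distinct elements in which deletions are allowed. The stream is \emph{strict} if no coordinate is ever negative.

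Kane, Nelson and Woodruff \cite{KNW10} solve the problem with
\[
O\big(\eps^{-2}\log N\cdot(\log(1/\eps)+\log\log(mM))\big)
\]
bits; see \cite{Wang23} for another algorithm with this bound. They keep $\eps^{-2}$ counters at each of $\log N$ sampling rates, and store every counter modulo a random prime. Du, Mitzenmacher, Woodruff and Yang \cite{DMWY} gave a lower bound of $\Omega(\eps^{-2}\log N\log\log(mM))$ for $\eps\ge N^{-0.49}$. Their argument passes through the reduction to linear sketches of \cite{AHLW16}, which needs the algorithm to be correct on extremely long streams. Recently Jiang, Liu and Yu \cite{JLY26} found a more efficient reduction. They proved a bound of $\Omega(\eps^{-2}\log(1+\eps^2N)\log\log m)$ for all small $\eps$, with unit updates and $m\ge N^{C_0}$, where $C_0$ is a large constant.

These results leave the term $\log(1/\eps)$ unexplained. It has a clear origin: a prime that is much smaller than $1/\eps$ may divide more than an $\eps$ fraction of the non-zero entries, and then these entries go uncounted. \emph{Is this term necessary?} The lower bounds also concern constant success probability only. Jayram and Woodruff \cite{JW13} obtained a factor $\log(1/\delta)$ for failure probability $\delta$, but without the factor $\log\log(mM)$. \emph{Must an algorithm pay both factors at once?}

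\subsection{Our Results}

The answer to the first question is no, and the answer to the second is yes. Suppose that $N$ is large, $\eps\le2^{-9}$, $m\ge2N^{1.01}$ and $M\le2^m$. We show in Theorem~\ref{thm:main} that with success probability $2/3$ the space complexity, for strict and for general streams alike, is
\begin{align*}
&\Theta\big(\eps^{-2}\log(2\eps^2N)\log\log(mM)\big) &&\text{if }\eps\ge N^{-1/2},\\
&\Theta\big(N\big(\log\log(mM)+\log\min\{N,1/(\eps^2N)\}\big)\big) &&\text{if }\eps\le N^{-1/2}.
\end{align*}
With failure probability $\delta\le1/3$, where $\log(1/\delta)\le(\eps^2N)^{0.99}$, it is
\[
\Theta\big(\eps^{-2}\log(1/\delta)\log(2\eps^2N)\log\log(mM)\big).
\]

\paragraph{Data Stream Upper Bounds.}
Our algorithm (Theorem~\ref{thm:upper}) removes the term $\log(1/\eps)$ from the bound of \cite{KNW10} and replaces $\log N$ by $\log(2\eps^2N)$. For $\eps=N^{-0.1}$ and $mM=\mathrm{poly}(N)$, for example, the space drops from $\eps^{-2}\log^2N$ to $\eps^{-2}\log N\log\log N$. The algorithm is explicit, and all its random bits are counted in its space. We do not attempt to match the constant update time of \cite{KNW10}.

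\paragraph{Data Stream Lower Bounds.}
For constant $\delta$, $\eps\ge N^{-1/2}$ and $m\ge N^{C_0}$, the matching lower bound for unit updates is that of \cite{JLY26}. We strengthen it in three ways. First, Theorem~\ref{thm:lower} gains the factor $\log(1/\delta)$. Second, it needs only short streams: $2N^{1.01}$ unit updates, or $N\log N$ updates of magnitude at most $N$, already force a factor $\log\log N$. Third, for $\eps<N^{-1/2}$, Theorem~\ref{thm:tiny} gives a further term. At $\eps=N^{-0.6}$ and polynomial $m$ it raises the bound from $N\log\log N$ to $N\log N$. A term of the same form was found for the second frequency moment by Green-Maimon and Zamir \cite{GZ26}. We leave open the exact complexity when $\log(1/\delta)$ exceeds both a constant and $(\eps^2N)^{0.99}$.

\paragraph{Bounds in the Learning Augmented Setting.}
Suppose an oracle reports whether the final frequency of a coordinate exceeds a threshold $T$. The lower bound of \cite{DMWY} in this setting matches the algorithm of \cite{JLLRW20} when $T=2^{\mathrm{poly}(1/\eps)}$. Theorem~\ref{thm:main} gives tight bounds for every $T\ge4$.

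\paragraph{Communication Complexity.}
In \sumequal, each of $k$ players holds a number, and they must decide whether the sum is zero. Viola \cite{Viola15} gave an $O(k\log k)$-bit protocol and showed that it is optimal modulo suitable primes. Over the integers he proved $\Omega(k\log\log k)$ for one-way protocols. We prove $\Omega(k\log k)$ over the integers for arbitrary protocols (Theorem~\ref{thm:sumequal}).

\subsection{Technical Overview}

We begin with the algorithm. Small primes give a biased count, but the bias can be estimated and subtracted. We hash the coordinates into about $\eps^{-2}$ blocks with $O(1)$ expected non-zero entries each. To count the non-zero entries of a block we have sketches of increasing quality, adapted from \cite{KNW10}: the sketch of quality $s$ costs $2^{3s/4}$ times as much as the cheapest one and has mean squared error $O(4^{-s})$. We store quality $s$ for only a $2^{-s}$ fraction of the blocks, and use these blocks to estimate the total difference between qualities $s$ and $s-1$. The differences telescope. Both their costs and their standard deviations form convergent geometric series. This is the principle of multilevel Monte Carlo \cite{Heinrich01,Giles08}.

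For the lower bound, $k$ players insert independent random vectors and a last player cancels their sum, as in \cite{Viola15,DMWY,HLY19,JLY26}. Conditioned on the memory states, the vectors stay independent. In one dimension, we show that if each player reveals at most a small multiple of $\log B$ bits, then the distribution of the sum is almost invariant under a shift by $(4B)!$. The last player thus cannot tell a final frequency of $0$ from one of $(4B)!$. Factorial shifts were used for this purpose in \cite{Viola15,DMWY}. We obtain the invariance with only $B^3$ players from the large sieve inequality, in the spirit of results on sums of dense sets of integers \cite{Sarkozy89}.

The difficulty is to pass to many coordinates, since the memory may store relations between them. Our solution is that the last player \emph{leaves a random half of the coordinates uncancelled}. They add a known amount to the norm, while their values hide the stored relations. A chain rule in random order then reduces everything to the one-dimensional statement, so the number of players does not grow with the dimension. Finally, a norm estimate lets the last player approximate random subset sums of the bits that we have shown to be hidden. As in reconstruction arguments \cite{DN03}, this is impossible, and a binomial tail bound supplies the factor $\log(1/\delta)$. The factor $\log(2\eps^2N)$ comes from geometrically growing weights, as in \cite{KNW10b,DMWY}.

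\section{Preliminaries}

Logarithms are to base $2$. We write $[n]=\{1,\dots,n\}$, $e(\theta)=e^{2\pi\mathrm{i}\theta}$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. Entropy, mutual information, statistical distance and Hamming distance are denoted by $\ent$, $I$, $\SD$ and $\dist$. The restriction of $x$ to $A\subseteq[N]$ is $x_A$.

An \emph{$(\eps,\delta)$-algorithm} makes one pass and, on every fixed admissible stream, outputs $\widetilde F$ with $|\widetilde F-\|x\|_0|\le\eps\|x\|_0$ with probability at least $1-\delta$. Its \emph{space} is the number of bits it keeps between updates. In lower bounds we also give it free access to a random string and to its position in the stream. In upper bounds it must store its random bits. A \emph{heavy hitters oracle with threshold $T$} tells the algorithm, for any $i$, whether $|x_i|>T$ at the end of the stream.

For $\delta\le1/3$, the median of $c$ independent runs fails with probability at most $(4\delta(1-\delta))^{c/2}=\delta^{\Omega(c)}$. Hence any constant power of $\delta$ can be reached at a constant factor in space. We call this \emph{amplification}.

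For a uniform bit $Z$ and a random variable $V$, let $\adv(Z\mid V)=\E\,\big|\E[(-1)^Z\mid V]\big|$. This is the statistical distance between the laws of $V$ given $Z=0$ and given $Z=1$. It cannot increase when $V$ is replaced by a function of $V$, and Pinsker's inequality gives $\adv(Z\mid V)\le\sqrt{2I(Z;V)}$.

We use the Paley--Zygmund inequality $\Pr[W\ge\theta\,\E W]\ge(1-\theta)^2(\E W)^2/\E W^2$, for $W\ge0$ and $0<\theta<1$, and the following case of the large sieve.

\begin{lemma}[\cite{MV73}]\label{lem:sieve}
If $\|\theta_j-\theta_{j'}\|\ge1/L$ for all $j\ne j'$, then for all complex $a_1,\dots,a_L$,
\[
\sum_j\Big|\sum_{y=1}^La_y\,e(y\theta_j)\Big|^2\le2L\sum_{y=1}^L|a_y|^2 .
\]
\end{lemma}

\section{Communication Complexity of Sum-Equal over the Integers}

In $\sumequal_k^w$, each of $k$ players holds an integer in $[-2^w,2^w]$, and they must decide whether the sum is zero. The players share random coins and may write on a common blackboard for any number of rounds.

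\begin{theorem}\label{thm:sumequal}
For all sufficiently large $k$ and all $w\ge4\log k$, the communication complexity of $\sumequal_k^w$ with error $1/3$ is $\Theta(k\log\min\{k,w\})$.
\end{theorem}

The theorem rests on the first of the next two lemmas, and the streaming bound rests on the second. Their proofs are at the end of the section. In both, $B\ge B_0$ and $k\ge B^3$ are integers, where $B_0$ is a sufficiently large constant, and
\begin{equation}\label{eq:params}
L=k2^{B^2},\qquad \Gamma=(4B)!\le L,\qquad d=(\log B-3)/4>0 .
\end{equation}
Moreover, $X_1,\dots,X_k$ are independent random variables with values in $[L]$, and $U=\sum_tX_t$.

\begin{lemma}\label{lem:smooth}
Suppose at least $k/8$ of the $X_t$ satisfy $\max_y\Pr[X_t=y]\le B/L$. Then for every integer $u$,
\[
\big|\Pr[U=u]-\Pr[U=u+\Gamma]\big|\le\frac1{100kL}.
\]
\end{lemma}

\begin{lemma}\label{lem:entropy}
If $\sum_t(\log L-\ent(X_t))\le kd$, then $\SD(U,U-\Gamma)\le1/4$.
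\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sumequal}]
The upper bounds $O(k\log k)$ and $O(k\log w)$ are due to Viola \cite{Viola15} and Nisan \cite{Nisan93}. For the lower bound let $r=k-1$ and $B=\lfloor\min\{r,w\}^{1/3}\rfloor$, and use \eqref{eq:params} with $r$ in place of $k$. Note that $rL=r^22^{B^2}\le2^w$.

Give the first $r$ players independent uniform elements of $[L]$, with sum $U$. Under $\mu_0$ the last player gets $-U$, and under $\mu_1$ it gets $\Gamma-U$. Its input lies in a fixed interval $K$ of at most $2rL$ integers. After amplifying to error $1/10$ and fixing the coins, we have a deterministic $c$-bit protocol whose acceptance probabilities under $\mu_0$ and $\mu_1$ differ by at least $4/5$. It partitions $[L]^r\times K$ into at most $2^c$ rectangles $R=R_1\times\dots\times R_k$, with constant output on each. Hence $\sum_R|\mu_0(R)-\mu_1(R)|\ge4/5$.

Suppose that $c+7\le(r/2)\log B$, and let $v(R)=\prod_{t\le r}|R_t|/L$. Both $\mu_0(R)$ and $\mu_1(R)$ are at most $v(R)$, so the rectangles with $v(R)<2^{-c-7}$ contribute at most $1/100$ to the sum. Any other rectangle has $v(R)\ge B^{-r/2}$, so at least half of $R_1,\dots,R_r$ have size at least $L/B$. Let $U_R$ be the sum of independent uniform elements of $R_1,\dots,R_r$. By Lemma~\ref{lem:smooth},
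\[
|\mu_0(R)-\mu_1(R)|\le v(R)\sum_{y\in R_k}\big|\Pr[U_R=-y]-\Pr[U_R=\Gamma-y]\big|\le\frac{v(R)\,|R_k|}{100rL}.
\]
Since the rectangles form a partition, $\sum_Rv(R)|R_k|=|K|\le2rL$. The whole sum is therefore at most $3/100$, a contradiction. So $c>(r/2)\log B-7$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Call $t$ \emph{flat} if $\max_y\Pr[X_t=y]\le B/L$, and relabel so that $1$ and $2$ are flat. Let $\varphi_t(\theta)=\E\,e(\theta X_t)$. For flat $t$ we have $\int_0^1|\varphi_t|^2=\sum_y\Pr[X_t=y]^2\le B/L$. Fourier inversion and Cauchy--Schwarz give
\begin{equation}\label{eq:fourier}
\big|\Pr[U=u]-\Pr[U=u+\Gamma]\big|\le\frac BL\cdot\sup_\theta\Big(|1-e(\Gamma\theta)|\prod_{t\ge3}|\varphi_t(\theta)|\Big).
\end{equation}
We bound the expression in the supremum in two cases.

Suppose $\|q\theta\|<1/L$ for some $q\in[4B]$. As $q$ divides $\Gamma$, we get $\|\Gamma\theta\|\le\Gamma/L$, and the expression is at most $2\pi\Gamma/L$.

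Otherwise the points $0,\theta,\dots,4B\theta$ are $1/L$-separated modulo $1$. For flat $t$, Lemma~\ref{lem:sieve} gives $\sum_{j=0}^{4B}|\varphi_t(j\theta)|^2\le2B$, so $|\varphi_t(j\theta)|^2<1/2$ for some $j\le4B$. Let $X_t'$ be an independent copy of $X_t$. Using $1-\cos j\alpha\le j^2(1-\cos\alpha)$,
\[
\tfrac12<1-|\varphi_t(j\theta)|^2=\E\big[1-\cos2\pi j\theta(X_t-X_t')\big]\le16B^2\big(1-|\varphi_t(\theta)|^2\big).
\]
Thus $|\varphi_t(\theta)|\le\exp(-1/(64B^2))$ for every flat $t$, and the expression is at most $2\exp(-(k/8-2)/(64B^2))$.

Since $B\le k^{1/3}$, the right side of \eqref{eq:fourier} is at most
\[
\frac1{kL}\max\Big\{\frac{2\pi B\,(4B)!}{2^{B^2}},\ 2k^{4/3}\exp\Big(-\frac{k/8-2}{64k^{2/3}}\Big)\Big\},
\]
and the maximum is below $1/100$ when $B_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
At least $k/2$ indices $t$ satisfy $\log L-\ent(X_t)\le2d$. For such a $t$, let $f$ be the law of $X_t$ and let $G_t=\{y:f(y)\le B/(2L)\}$. Since $z\log z\ge-1$ for $z\ge0$, and $\log(B/2)=4d+2$,
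\[
2d\ge\sum_yf(y)\log(Lf(y))\ge(4d+2)\Pr[X_t\notin G_t]-1 .
\]
So $\Pr[X_t\in G_t]\ge1/2$, and conditioned on this event $X_t$ takes no value with probability above $B/L$.

Now condition on which of the events $X_t\in G_t$ occur. This keeps the $X_t$ independent. By a Chernoff bound, at least $k/8$ of the events occur, except with probability $e^{-k/32}$. When they do, Lemma~\ref{lem:smooth} applies. As $U$ and $U-\Gamma$ together take at most $2kL$ values, their conditional statistical distance is at most $1/100$. By convexity, $\SD(U,U-\Gamma)\le1/100+e^{-k/32}\le1/4$.
\end{proof}

\section{Lower Bound for Hamming Norm Estimation}

In this section a stream is \emph{admissible} if it has at most $m$ updates, each of magnitude at most $M$, and $0\le x_i\le T$ holds for all $i$ at all times. We assume $m\ge2N$, $M\ge1$ and $T\ge4$. On admissible streams a heavy hitters oracle with threshold $T$ always gives the same answer, so the bounds below also hold when it is available.

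\begin{theorem}\label{thm:lower}
Let $\eps\le2^{-9}$ and $\delta\le1/3$, and suppose that $\kappa:=\eps^{-2}\log(1/\delta)\le N$. Let
\[
\lambda=\min\{m/N,\ \log(mM/N),\ \log T\}.
\]
Every $(\eps,\delta)$-algorithm uses $\Omega\big(\kappa\log(2N/\kappa)\log(2\lambda)\big)$ bits of space.
\end{theorem}

\begin{theorem}\label{thm:tiny}
Let $\rho=\min\{1/(\eps^2N),\,N,\,T,\,mM/N\}$ and suppose that $\rho\ge2^{18}$. Every $(\eps,1/3)$-algorithm uses $\Omega(N\log\rho)$ bits of space.
\end{theorem}

Theorem~\ref{thm:tiny} is proved in Appendix~\ref{sec:tiny}. Both proofs end with the following lemma, which we prove at the end of this section.

\begin{lemma}\label{lem:subset}
Let $Z\in\zo^n$ and $V$ be jointly distributed, and let $Z'$ be a conditionally independent copy of $Z$ given $V$. Let $Q$ be a uniform subset of $[n]$, independent of $(Z,Z',V)$. Let $G$ be any real function of $(V,Q)$, put $\mathrm{err}=|G-\sum_{i\in Q}Z_i|$, and let $g\ge1$ be an integer.
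\begin{itemize}
\item[(a)] If $D\ge g$ and $\Pr[\dist(Z,Z')\ge D]\ge\beta$, then $\Pr\big[\mathrm{err}\ge\sqrt{gD/128}\,\big]\ge\beta\,16^{-g}/2$.
\item[(b)] If $Z$ is uniform, $n\ge8g$ and $\frac1n\sum_i\adv(Z_i\mid V)\le\frac12$, then $\Pr\big[\mathrm{err}\ge\sqrt{gn}/32\big]>16^{-g-1}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $g=\lfloor\log(1/\delta)\rfloor\ge1$. By amplification we may assume that the algorithm fails with probability at most $16^{-g-1}$. Let $S$ be its space, and set
\[
n=\lfloor g/(2^{15}\eps^2)\rfloor,\qquad \Lambda=\lfloor\log(N/(2n))\rfloor .
\]
Then $n=\Theta(\kappa)$, $n\ge8g$, $\Lambda\ge\log(2N/\kappa)$, and
\begin{equation}\label{eq:accuracy}
4\eps n<\sqrt{gn}/32 .
\end{equation}
For each \emph{level} $j\in\{0,\dots,\Lambda-1\}$ and each $i\in[2n]$, reserve a \emph{group} $(j,i)$ of $2^j$ coordinates. The groups are disjoint and use $2n(2^\Lambda-1)\le N$ coordinates. All coordinates of a group receive the same updates.

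We first assume $\lambda\ge\lambda_0$, for a sufficiently large constant $\lambda_0$. Let $B=\lfloor\lambda^{1/4}\rfloor$ and $k=B^3$, and take $L,\Gamma,d$ from \eqref{eq:params}. Then $k+1\le\lambda/2$ and $4kL\le2^\lambda$. We will show that $S>\Lambda nd/4$, which is the claimed bound because $d=\Omega(\log\lambda)$.

\paragraph{The hard distribution.}
For $t=1,\dots,k$, player $t$ adds $X_t(j,i)$ to every group $(j,i)$. These numbers are independent and uniform in $[L]$. Write $X(j,i)=(X_t(j,i))_{t\in[k]}$ and $U(j,i)=\sum_tX_t(j,i)$. Write $X(j,A)$ for the collection of $X(j,i)$ with $i\in A$, and $X(>j)$ for all inputs on levels above $j$.

Independently and uniformly, choose a level $J$, a set $A=\{a_1<\dots<a_n\}\subseteq[2n]$, a string $Z\in\zo^n$ and a set $Q\subseteq[n]$. Let
\[
W_i=U(J,a_i)-\Gamma Z_i\qquad(i\in[n]).
\]
A last player subtracts $U(j,i)$ from every group with $j>J$, and subtracts $W_i$ from group $(J,a_i)$ for every $i\in Q$. It does not touch any other group.

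Each change is split into updates of the same sign and of magnitude at most $M$. Each of the first $k$ players pads its part to a fixed length with zero updates. Frequencies stay in $[0,kL]\subseteq[0,T]$. Each coordinate receives at most $k\lceil L/M\rceil+\lceil kL/M\rceil\le k+1+2kL/M\le m/N$ updates. The stream is therefore admissible.

Fix the random string of the algorithm so that it fails with probability at most $16^{-g-1}$ on this distribution. Let $\Pi$ list its memory states after players $1,\dots,k$, so that $\ent(\Pi)\le kS$, and let
\[
V=\big(J,\ A,\ \Pi,\ X(>J),\ W_1,\dots,W_n\big).
\]
The output is a function of $(V,Q)$, and $Q$ is independent of $(Z,V)$. Untouched groups are non-zero, so at the end
\[
\|x\|_0=2n(2^J-1)+2^J\Big(2n-|Q|+\sum_{i\in Q}Z_i\Big)\le4n\,2^J .
\]
A correct output thus determines $\sum_{i\in Q}Z_i$ to within $4\eps n$. By \eqref{eq:accuracy} and Lemma~\ref{lem:subset}(b),
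\begin{equation}\label{eq:advlarge}
\frac1n\sum_{i=1}^n\adv(Z_i\mid V)>\frac12 .
\end{equation}

\paragraph{The information in one group.}
For a level $j$ and $r\in[2n]$, let $I_{j,r}$ be the average of
\[
I\big(X(j,a);\Pi\mid X(>j),X(j,R)\big)
\]
over all $R\subseteq[2n]$ of size $r-1$ and all $a\notin R$. Apply the chain rule with the levels in decreasing order and the groups of each level in random order. It gives $\sum_{j,r}I_{j,r}\le kS$. Since the inputs are independent, the displayed quantity equals $I(X(j,a);\Pi,X(>j),X(j,R))$, which can only grow with $R$. So $I_{j,r}$ is non-decreasing in $r$, as in Han's inequality \cite{Han78}, and
\begin{equation}\label{eq:han}
\frac1\Lambda\sum_jI_{j,n}\le\frac{kS}{\Lambda n}.
\end{equation}

For $i\in[n]$ let $Y_i=(J,A,\Pi,X(>J),X(J,A\setminus\{a_i\}))$, and for a value $y$ of $Y_i$ let
\[
\Delta_i(y)=k\log L-\ent\big(X(J,a_i)\mid Y_i=y\big)\ge0 .
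\]
Then $\frac1n\sum_i\E\,\Delta_i(Y_i)$ is exactly the left side of \eqref{eq:han}.

\paragraph{Reduction to one dimension.}
Fixing $\Pi$ imposes a separate condition on each player, namely that its input moves the algorithm from one given state to the next. Fixing some of the inputs also imposes separate conditions. Hence, given $Y_i=y$, the variables $X_1(J,a_i),\dots,X_k(J,a_i)$ are independent, and $\Delta_i(y)$ is the sum of their entropy deficiencies. If $\Delta_i(y)\le kd$, then Lemma~\ref{lem:entropy} shows that $U(J,a_i)$ and $U(J,a_i)-\Gamma$ have conditional statistical distance at most $1/4$.

Now $V$ is a function of $Y_i$, $W_i$ and the bits of $Z$ other than $Z_i$, and $Z$ is independent of $(J,A)$ and of the inputs. Therefore
\[
\adv(Z_i\mid V)\le\frac14+\Pr[\Delta_i(Y_i)>kd]\le\frac14+\frac{\E\,\Delta_i(Y_i)}{kd}.
\]
Averaging over $i$ and using \eqref{eq:advlarge} and \eqref{eq:han}, we get $\frac12<\frac14+S/(\Lambda nd)$, as required.

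\paragraph{The case $\lambda<\lambda_0$.}
Here it is enough to show $S>\Lambda n/8$. We use two players and only the groups with $i\le n$. The first player adds an independent uniform bit $X(j,i)$ to each group, leaving the algorithm in state $\sigma$. The second player subtracts these bits on the levels above $J$. It adds $1$ to all groups below level $J$, and to the groups $(J,i)$ with $i\notin Q$. This stream has at most $2N$ unit updates and is admissible. Fix the random string as before.

Let $Z=X(J,[n])$ and $V=(J,\sigma,X(>J))$. The final norm is $n(2^J-1)+2^J(n-|Q|+\sum_{i\in Q}Z_i)$, so \eqref{eq:advlarge} holds again. The chain rule gives $\sum_iI(Z_i;V)\le I(Z;V)\le S/\Lambda$. By Pinsker's inequality and concavity, the left side of \eqref{eq:advlarge} is at most $\sqrt{2S/(\Lambda n)}$. Hence $S>\Lambda n/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subset}]
(a) A sum $\xi$ of $b$ independent uniform signs has $\E\xi^2=b$ and $\E\xi^4\le3b^2$. By Paley--Zygmund and symmetry, $\Pr[\xi\ge\sqrt b/2]\ge3/32>1/16$. Split $D'\ge g$ signs into $g$ blocks, each of size at least $D'/(2g)$. It follows that their total is at least $\sqrt{gD'/8}$ with probability at least $16^{-g}$, and the same holds for the negated total.

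Fix $Z,Z'$ at distance $D'\ge D$. Then $\sum_{i\in Q}(Z_i-Z_i')$ is a constant plus half of a sum of $D'$ independent signs. Taking the tail that agrees with the sign of the constant, its absolute value is at least $\sqrt{gD/32}$ with probability at least $16^{-g}$. In that event $G$ is at distance at least $\sqrt{gD/128}$ from one of $\sum_{i\in Q}Z_i$ and $\sum_{i\in Q}Z_i'$. The claim follows because $(Z,V,Q)$ and $(Z',V,Q)$ have the same law.

(b) Let $\mu_i=\E[(-1)^{Z_i}\mid V]$. Then $\Pr[Z_i\ne Z_i']=(1-\E\mu_i^2)/2\ge(1-\adv(Z_i\mid V))/2$, so $\E\,\dist(Z,Z')\ge n/4$. The distance is at most $n$, so it is at least $n/8$ with probability at least $1/7$. Apply (a) with $D=n/8$ and $\beta=1/7$.
\end{proof}

\section{Upper Bound for Hamming Norm Estimation}

We now allow streams of any length, strict or not. The only assumption is that $|x_i|\le T$ for all $i$ at the end of the stream.

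\begin{theorem}\label{thm:upper}
For $N\ge2$, $T\ge4$ and $0<\eps\le1/2$ there is an $(\eps,1/3)$-algorithm whose space is
\begin{align*}
&O\big(\eps^{-2}\log(2\eps^2N)\log\log T\big)&&\text{if }\eps\ge N^{-1/2},\\
&O\big(N\big(\log\log T+\log\min\{N,T,1/(\eps^2N)\}\big)\big)&&\text{if }\eps\le N^{-1/2}.
\end{align*}
\end{theorem}

Write $F=\|x\|_0$ and $\ell=\log\log T\ge1$. Padding lets us assume that $N$ is a power of two. A \emph{random prime of strength $a$} is a uniform choice among the first $a\lceil\log T\rceil$ primes. It has $O(\log a+\ell)$ bits, and it divides a given non-zero $x_i$ with probability at most $1/a$.

We need two lemmas, whose proofs are at the end of the section. The first is a version of the exact counter for small supports in \cite{KNW10}.

\begin{lemma}\label{lem:counter}
For each integer $s\ge0$ there is a sketch with a random seed of $O((s+1)(\log N+s+\ell))$ bits and the following properties. For any fixed $A\subseteq[N]$ it processes the updates to $A$ in $O(2^{3s/4}\ell)$ bits, not counting the seed. It returns a number $C_s(A)$ with $0\le C_s(A)\le\|x_A\|_0$. If $\|x_A\|_0\le2^{s/4}$, then $\Pr[C_s(A)\ne\|x_A\|_0]\le4^{-s}$.
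\end{lemma}

The second lemma describes the multilevel estimator. Let $D$ be a power of two and identify $\{0,\dots,D-1\}$ with the field $\mathbb F_D$. Let $\pi(b)=\alpha b+\beta$, with $\alpha\ne0$ and $\beta$ uniform. For $0\le t\le\log D$ put $P_t=\{b:\pi(b)<D2^{-t}\}$. These sets are nested and $|P_t|=D2^{-t}$.

\begin{lemma}\label{lem:multi}
Let $F_b$ and $c_{b,t}$, for $0\le b<D$ and $0\le t\le\log D$, be random variables that are jointly independent of $\pi$. Suppose that $\sum_b\E(c_{b,t}-F_b)^2\le v\,4^{-t}$ for every $t$. Then
\[
Y=\sum_bc_{b,0}+\sum_{t=1}^{\log D}2^t\sum_{b\in P_t}(c_{b,t}-c_{b,t-1})
\]
satisfies $\E\big(Y-\sum_bF_b\big)^2\le144v$.
\end{lemma}

Computing $Y$ requires $c_{b,t}$ only for $b\in P_t$. No independence among the $c_{b,t}$ is assumed, so all blocks can share their seeds.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The algorithm keeps one estimator for each \emph{scale} $j\in\{0,\dots,\log N\}$, and chooses among them at the end, as in \cite{KNW10}. Call a scale $j$ \emph{good} if $F/200\le2^j\le100F$.

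\paragraph{Finding a good scale.}
Hash $[N]$ pairwise independently to strings of $\log N$ bits, and let $A_j'$ be the set of coordinates whose first $j$ bits are zero. Maintain $C_{36}(A_j')$ for all $j$, with one shared seed. This takes $O(\ell\log N)$ bits, and its randomness is independent of everything below. If all these values are zero, output $0$; this is always correct when $F=0$. Otherwise let $\hat\jmath$ be the largest $j$ with $C_{36}(A_j')>0$.

Suppose $F\ge1$. The sets $A_j'$ are nested, so with probability at least $0.99$ none with $2^j>100F$ meets the support of $x$. Let $j^*\ge0$ be the least integer with $F\le200\cdot2^{j^*}$. If $j^*=0$, then $A'_{j^*}$ contains between $1$ and $200$ non-zero coordinates. Otherwise their expected number lies in $(100,200]$, and by Chebyshev's inequality their number lies in $[1,400]$ with probability at least $0.99$. Since $400\le2^{36/4}$, Lemma~\ref{lem:counter} then gives $\hat\jmath\ge j^*$ except with probability $4^{-36}$. So $\hat\jmath$ is good with probability at least $0.97$.

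\paragraph{The estimator at scale $j$.}
Let $K=\Theta(\eps^{-2})$ be a power of two that is a sufficiently large multiple of $\eps^{-2}$. Let $h$ be a $10$-wise independent hash function from $[N]$ to strings of $\log N$ bits, and let $h_j(i)$ be the integer formed by the first $j$ bits of $h(i)$. Put
\[
D_j=\min\{2^j,K\},\qquad r_j=\log(K/D_j),\qquad A_b=\{i:h_j(i)=b\}\quad(0\le b<D_j).
\]
We use Lemma~\ref{lem:multi} with $D=D_j$, $F_b=\|x_{A_b}\|_0$ and $c_{b,t}=C_{r_j+t}(A_b)$. The sketch for $c_{b,t}$ is maintained only if $b\in P_t$. The estimate is $\widetilde F_j=(2^j/D_j)\,Y$. There is one seed for each $C_s$ with $s\le\log K$, and one permutation for each value of $D_j$. They are independent of each other and of $h$, and are shared by all blocks and scales.

Let $j$ be good. Each $F_b$ is a sum of $10$-wise independent indicators with total mean at most $200$, so $\E F_b^{10}=O(1)$. By Lemma~\ref{lem:counter},
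\[
\E\big(C_s(A_b)-F_b\big)^2\le\E\big[F_b^2\,\mathbf 1\{F_b>2^{s/4}\}\big]+4^{-s}\,\E F_b^2\le4^{-s}\big(\E F_b^{10}+\E F_b^2\big)=O(4^{-s}).
\]
So Lemma~\ref{lem:multi} applies with $v=O(D_j4^{-r_j})=O(D_j^2/K)$, and
\[
\E\Big(\widetilde F_j-\frac{2^j}{D_j}\sum_bF_b\Big)^2=O(4^j/K)=O(F^2/K).
\]
If $2^j\le K$, then $(2^j/D_j)\sum_bF_b$ equals $F$. Otherwise it has mean $F$ and variance at most $2^jF/K\le100F^2/K$. In both cases $\E(\widetilde F_j-F)^2=O(F^2/K)$. By the choice of $K$, we get $\Pr[|\widetilde F_j-F|>\eps F]\le1/10$.

At scale $j$, the sketch $C_s$ is stored for $K2^{-s}$ blocks, for each $s$ with $r_j\le s\le\log K$. The space of this scale is
\begin{equation}\label{eq:space}
\sum_{s\ge r_j}K2^{-s}\cdot O(2^{3s/4}\ell)=O\big(K\ell\,2^{-r_j/4}\big).
\end{equation}
The function $h$, the seeds and the permutations take $O(\log^2K\cdot(\log(NK)+\ell))$ bits in total.

\paragraph{The case $\eps\ge N^{-1/2}$.}
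We keep all scales and output $\widetilde F_{\hat\jmath}$. This fails with probability at most $0.13$. The scales with $2^j\le K$ have distinct values of $r_j$, so by \eqref{eq:space} they cost $O(K\ell)$ together. There are at most $\log(2\eps^2N)$ other scales, each of cost $O(K\ell)$. Since $\log N\le\log K+\log(2\eps^2N)$, the seeds and the computation of $\hat\jmath$ also fit in $O(K\ell\log(2\eps^2N))$ bits.

\paragraph{The case $\eps\le N^{-1/2}$.}
Storing $x$ modulo $2T+1$ takes $O(N\log T)$ bits. Also, an estimate with $\eps=1/(3N)$ can be rounded to the exact answer. It therefore suffices to achieve space $O(N(\ell+\log\rho))$ when $\rho:=1/(\eps^2N)$ lies in $[1,9N]$.

Keep only the scales with $2^j\le N/\rho^3$. As $K\ge N\rho$, they have distinct values of $r_j$, all with $2^{-r_j}\le\rho^{-4}$. By \eqref{eq:space} they cost $O(K\ell/\rho)=O(N\ell)$ together. The seeds and the computation of $\hat\jmath$ also take $O(N\ell)$ bits. If $\hat\jmath$ is one of these scales, output $\widetilde F_{\hat\jmath}$.

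Otherwise, if $\hat\jmath$ is good, then $F\ge N/(100\rho^3)$. For this situation we keep one more instance of Lemma~\ref{lem:multi}, with $D=N$ and one coordinate in each block. Let $a=\lceil144000\rho^4\rceil$, let $p_t$ be a random prime of strength $4^ta$, and set
\[
F_i=\mathbf 1\{x_i\ne0\},\qquad c_{i,t}=\mathbf 1\{p_t\nmid x_i\}.
\]
We store $x_i\bmod p_t$ for $i\in P_t$. Including the primes and the permutation, this takes
\[
\sum_tN2^{-t}\cdot O(t+\log\rho+\ell)=O\big(N(\ell+\log\rho)\big)
\]
bits. The lemma applies with $v=F/a$. Since $\eps^2F\ge1/(100\rho^4)$, it gives $\E(Y-F)^2\le144F/a\le\eps^2F^2/10$. We output $Y$, and the total failure probability is again at most $0.13$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:counter}]
Let $u=2^{\lceil s/4\rceil}$. Choose a pairwise independent map from $[N]$ to $4u^2$ buckets and a random prime $p$ of strength $4u$. For each bucket, maintain modulo $p$ the sum of the $x_i$ with $i\in A$ that fall in it. The number of non-zero sums never exceeds $\|x_A\|_0$.

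Suppose $\|x_A\|_0\le u$. Two non-zero coordinates of $A$ share a bucket with probability at most $1/8$, and $p$ divides one of these coordinates with probability at most $1/4$. If neither happens, the number of non-zero sums is exactly $\|x_A\|_0$. Let $C_s(A)$ be the maximum over $2s+1$ independent repetitions, which is wrong with probability at most $4^{-s}$. The sums occupy $O((s+1)2^{s/2}(s+\ell))=O(2^{3s/4}\ell)$ bits, and each repetition has a seed of $O(\log N+s+\ell)$ bits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multi}]
For $t\ge1$ let $\eta_{b,t}=c_{b,t}-c_{b,t-1}$ and $E_t=2^t\sum_{b\in P_t}\eta_{b,t}-\sum_b\eta_{b,t}$. By telescoping,
\[
Y-\sum_bF_b=\sum_b(c_{b,\log D}-F_b)+\sum_{t=1}^{\log D}E_t .
\]
By Cauchy--Schwarz, the first sum has second moment at most $D\cdot v\,4^{-\log D}\le v$.

Fix $t\ge1$ and let $q=2^{-t}$. The map $\pi$ sends any two distinct points to a uniform pair of distinct points. So the indicators of the events $b\in P_t$ have mean $q$ and pairwise covariance $-q(1-q)/(D-1)$. For fixed values of the $\eta_{b,t}$, this gives
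\[
\E_\pi E_t^2=\frac{1-q}{q(D-1)}\Big(D\sum_b\eta_{b,t}^2-\Big(\sum_b\eta_{b,t}\Big)^2\Big)\le2^{t+1}\sum_b\eta_{b,t}^2 .
\]
The hypothesis gives $\sum_b\E\eta_{b,t}^2\le2v(4^{-t}+4^{1-t})=10v\,4^{-t}$, and hence $\E E_t^2\le20v\,2^{-t}$. By the triangle inequality in $L^2$, the root mean squared error is at most $\sqrt v\,\big(1+\sqrt{20}\sum_{t\ge1}2^{-t/2}\big)\le12\sqrt v$.
\end{proof}

\section{Tightness of the Space Bounds}

We now combine the two sides. Without an oracle, put $T=mM$ in the following theorem.

\begin{theorem}\label{thm:main}
Let $N\ge2^{19}$, $m\ge2N^{1.01}$, $1\le M\le2^m$, $4\le T\le mM$ and $0<\eps\le2^{-9}$. Consider streams of at most $m$ updates of magnitude at most $M$, either strict or general, with a heavy hitters oracle of threshold $T$.
\begin{itemize}
\item[(a)] The optimal space of an $(\eps,1/3)$-algorithm is $\Theta(\eps^{-2}\log(2\eps^2N)\log\log T)$ if $\eps\ge N^{-1/2}$. It is $\Theta(N(\log\log T+\log\min\{N,T,1/(\eps^2N)\}))$ if $\eps\le N^{-1/2}$.
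\item[(b)] If $\delta\le1/3$ and $\log(1/\delta)\le(\eps^2N)^{0.99}$, the optimal space of an $(\eps,\delta)$-algorithm is
\[
\Theta\big(\eps^{-2}\log(1/\delta)\log(2\eps^2N)\log\log T\big).
\]
\end{itemize}
\end{theorem}

\begin{proof}
For $T=mM$, the upper bounds are Theorem~\ref{thm:upper} and the median of $O(\log(1/\delta))$ copies. For smaller $T$ we treat heavy and light coordinates separately, as in \cite{JLLRW20}. Updates to coordinates with final $|x_i|\le T$ go to the algorithm of Theorem~\ref{thm:upper}. All other coordinates end up non-zero, so we only have to count the distinct ones that appear. This can be done to within $1\pm\eps$ with probability $2/3$ in $O(\eps^{-2}+\log N)$ bits \cite{KNW10}, or exactly in $N$ bits. Amplify both estimates and add them.

For the lower bounds, note that $m/N\ge m^{0.009}$ and $\log(mM)\le2m$. Hence the parameter of Theorem~\ref{thm:lower} satisfies $\log(2\lambda)=\Omega(\log\log T)$. In (b) we have $N/\kappa\ge(\eps^2N)^{0.01}\ge1$, and Theorem~\ref{thm:lower} gives the claim. The same theorem gives (a) when $\eps^2N\ge\log3$.

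If $\eps^2N<\log3$, apply Theorem~\ref{thm:lower} with the larger error $\sqrt{(\log3)/N}\le2^{-9}$ to obtain $\Omega(N\log\log T)$. It remains to account for the term $N\log\rho'$, where $\rho'=\min\{N,T,1/(\eps^2N)\}$ and $\eps\le N^{-1/2}$. The parameter of Theorem~\ref{thm:tiny} satisfies $\rho\ge(\rho')^{0.01}$. So either that theorem gives $\Omega(N\log\rho')$, or $\rho'=O(1)$ and the term is absorbed.
\end{proof}

\appendix
\section{The Lower Bound for Very Small $\eps$}\label{sec:tiny}

\begin{proof}[Proof of Theorem~\ref{thm:tiny}]
Amplify so that the failure probability is at most $2^{-13}$, and let $S$ be the space. Put $B=\lfloor\rho/2^{10}\rfloor\ge2^8$, and suppose for contradiction that $S\le(N/4)\log B$.

Let $X,Y\in[B]^N$ and $Q\subseteq[N]$ be independent and uniform. Let $\chi_i=\mathbf 1\{Y_i\le X_i\}$ and $Z_i=\mathbf 1\{Y_i=X_i\}$. The stream first adds $X$, padded to a fixed length, which leaves the algorithm in a state $\sigma$. It then subtracts $Y_i$ from each coordinate $i\in Q$ with $\chi_i=1$. Frequencies stay in $[0,B]$, and there are at most $2N\lceil B/M\rceil\le m$ updates, so the stream is admissible. Fix the random string so that the failure probability on this distribution is at most $2^{-13}$.

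Let $V=(\sigma,Y,\chi)$. The final norm is $N-\sum_{i\in Q}Z_i$. So a function of $(V,Q)$ approximates $\sum_{i\in Q}Z_i$ to within $\eps N$, except with probability $2^{-13}$.

Let $Z'$ be a conditionally independent copy of $Z$ given $V$, and let $V_i$ be $V$ with $(Y_i,\chi_i)$ removed. Since $Y$ is independent of $X$,
\[
\sum_i\ent(X_i\mid V_i)\ge\ent(X\mid V)\ge N\log B-S-N .
\]
Fix a value of $V_i$, and let $f$ be the conditional law of $X_i$. The variable $Y_i$ is uniform and independent of $(X_i,V_i)$. Given also $Y_i=y$ and $\chi_i=1$, the law of $X_i$ is $f$ conditioned on being at least $y$. Therefore
\[
\Pr[Z_i=1,\ Z_i'=0\mid V_i]=\frac1B\sum_{y:f(y)>0}f(y)\,\frac{\sum_{z>y}f(z)}{\sum_{z\ge y}f(z)}\ge\frac1B\sum_{y<z}f(y)f(z)=\frac{1-\sum_yf(y)^2}{2B}.
\]
By Fano's inequality, $1-\sum_yf(y)^2\ge1-\max_yf(y)\ge(\ent(f)-1)/\log B$. Using the symmetry between $Z$ and $Z'$ and summing over $i$,
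\[
\E\,\dist(Z,Z')\ge\frac{N\log B-S-2N}{B\log B}\ge\frac N{2B}.
\]
The weights of $Z$ and $Z'$ are binomial with mean $N/B\ge1$, so $\E\,\dist(Z,Z')^2\le8(N/B)^2$. By Paley--Zygmund, $\dist(Z,Z')\ge N/(4B)$ with probability at least $1/128$.

Apply Lemma~\ref{lem:subset}(a) with $g=1$, $D=N/(4B)\ge1$ and $\beta=1/128$. With probability at least $2^{-12}$, the approximation is off by at least $\sqrt{N/(512B)}$. This exceeds $\eps N$ because $B\le1/(2^{10}\eps^2N)$, a contradiction. Hence $S>(N/4)\log B=\Omega(N\log\rho)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHLW16} Y.~Ai, W.~Hu, Y.~Li, and D.~P. Woodruff. New characterizations in turnstile streams with applications. CCC 2016.
\bibitem{CDIM03} G.~Cormode, M.~Datar, P.~Indyk, and S.~Muthukrishnan. Comparing data streams using Hamming norms (how to zero in). \emph{IEEE Trans. Knowl. Data Eng.} 15, 2003.
\bibitem{DN03} I.~Dinur and K.~Nissim. Revealing information while preserving privacy. PODS 2003.
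\bibitem{DMWY} E.~Du, M.~Mitzenmacher, D.~P. Woodruff, and G.~Yang. Separating $k$-player from $t$-player one-way communication, with applications to data streams. arXiv:1905.07135. Preliminary version in ICALP 2019.
\bibitem{Giles08} M.~B. Giles. Multilevel Monte Carlo path simulation. \emph{Operations Research} 56, 2008.
\bibitem{GZ26} N.~Green-Maimon and O.~Zamir. Tight bounds for low-error frequency moment estimation and the power of multiple passes. ICALP 2026.
\bibitem{Han78} T.~S. Han. Nonnegative entropy measures of multivariate symmetric correlations. \emph{Information and Control} 36, 1978.
\bibitem{Heinrich01} S.~Heinrich. Multilevel Monte Carlo methods. Large-Scale Scientific Computing, 2001.
\bibitem{HLY19} K.~Hosseini, S.~Lovett, and G.~Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
\bibitem{JW13} T.~S. Jayram and D.~P. Woodruff. Optimal bounds for Johnson--Lindenstrauss transforms and streaming problems with subconstant error. \emph{ACM Trans. Algorithms} 9, 2013.
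\bibitem{JLY26} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv:2604.22052, 2026.
\bibitem{JLLRW20} T.~Jiang, Y.~Li, H.~Lin, Y.~Ruan, and D.~P. Woodruff. Learning-augmented data stream algorithms. ICLR 2020.
\bibitem{KNW10} D.~M. Kane, J.~Nelson, and D.~P. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
\bibitem{KNW10b} D.~M. Kane, J.~Nelson, and D.~P. Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010.
\bibitem{MV73} H.~L. Montgomery and R.~C. Vaughan. The large sieve. \emph{Mathematika} 20, 1973.
\bibitem{Nisan93} N.~Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, 1993.
\bibitem{Sarkozy89} A.~S\'ark\"ozy. Finite addition theorems, I. \emph{J. Number Theory} 32, 1989.
\bibitem{Viola15} E.~Viola. The communication complexity of addition. \emph{Combinatorica} 35, 2015.
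\bibitem{Wang23} D.~Wang. Probabilistic counting in generalized turnstile models. arXiv:2310.14977, 2023.
\end{thebibliography}

\end{document}
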